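\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bX}{\mathbb X}
\newcommand{\Gh}{\widehat G}
\newcommand{\Sb}{\bar S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
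\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sR}{\mathsf R}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\wh}{\mathrm{wh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\tr}{tr}

\title{Cyclic base change and the local Langlands correspondence\\ for supercuspidal parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a quasi-split group over a $p$-adic field, with no condition on $p$. We prove that the fibre of the Fargues--Scholze correspondence over a supercuspidal parameter is an $L$-packet of the predicted form. It has exactly one generic member, it is parametrized by the irreducible representations of the centralizer of the parameter, and it carries exactly one stable character. The proof is by solvable descent. It rests on a refinement of Haines's base change conjecture for the stable Bernstein center, which we prove for all cyclic extensions by comparing two multiplicative Hitchin fibrations over the Fargues--Fontaine curve.
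\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field with Galois group $\Gamma$ and Weil group $W_F$, and let $G$ be a quasi-split connected reductive group over $F$. Let $E/F$ be a cyclic extension of degree $r$, possibly ramified, with generator $\theta$. The norm $\delta\mapsto\delta\theta(\delta)\cdots\theta^{r-1}(\delta)$ relates twisted conjugacy in $G(E)$ to conjugacy in $G(F)$.

\begin{defn}
Functions $\phi\in C_c^\infty(G(E))$ and $f\in C_c^\infty(G(F))$ are associated if, for every strongly regular $\gamma\in G(F)$, the stable orbital integral $\SO_\gamma(f)$ equals $\SO_{\delta\theta}(\phi)$ when $\gamma$ is a norm of $\delta$, and vanishes when $\gamma$ is not a norm.
\end{defn}

A base change fundamental lemma says that certain central functions are associated. For unramified $G$ and $E/F$, such lemmas are due to Clozel and Labesse at hyperspecial level \cite{Clo90,Lab90}, to Haines at parahoric level and for depth zero principal series \cite{Hai09,Hai12}, and to S.~Li for principal series of any depth when $p$ is prime to the order of the Weyl group \cite{Li26}. Li's paper was the starting point of this one. These results are evidence for the following conjecture of \cite{Hai14}; for $\mathrm{GL}_n$ see \cite{Sch13a}. Let $\mathfrak Z^{\rm st}(G)$ be the ring of regular functions on the variety of semisimple $L$-parameters. Restriction $\varphi\mapsto\varphi_E=\varphi|_{W_E}$ defines a homomorphism $b:\mathfrak Z^{\rm st}(G_E)\to\mathfrak Z^{\rm st}(G)$.

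\begin{conj}[Haines]\label{conj}
If $\phi$ and $f$ are associated, then so are $Z*\phi$ and $b(Z)*f$ for all $Z\in\mathfrak Z^{\rm st}(G_E)$.
\end{conj}

Haines had to assume the local Langlands correspondence in order to let $\mathfrak Z^{\rm st}(G)$ act. Fargues and Scholze \cite{FS} have since constructed an action, and with it a semisimple parameter $\varphi_\pi$ for every irreducible representation $\pi$. We always use their action.

\begin{thm}\label{bc}
Conjecture \ref{conj} holds for every quasi-split $G$ and every cyclic extension $E/F$.
\end{thm}

The larger question is whether $\pi\mapsto\varphi_\pi$ is the correspondence that Haines assumed, that is, whether its fibres are the predicted packets. Call $\varphi:W_F\to{}^LG$ \emph{supercuspidal} if it is semisimple and its centralizer $S_\varphi\subset\Gh$ is finite modulo $Z(\Gh)^\Gamma$. Put $\Sb_\varphi=S_\varphi/Z(\Gh)^\Gamma$. For basic $b\in B(G)$, let $\Pi_\varphi(G_b)$ be the set of irreducible representations of the inner form $G_b(F)$ with parameter $\varphi$. They are all supercuspidal. Our main theorem is the following.

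\begin{thm}\label{main}
Let $G$ be quasi-split over $F$, let $\mathfrak w$ be a Whittaker datum, and let $\varphi$ be a supercuspidal parameter.
\begin{itemize}
\item[(1)] The set $\Pi_\varphi(G)$ contains exactly one $\mathfrak w$-generic representation.
\item[(2)] There is a bijection $\rho\mapsto\pi_\rho$ from the set $\Irr(S_\varphi)$ of irreducible algebraic representations onto $\coprod_{b\ \rm basic}\Pi_\varphi(G_b)$. The representation $\pi_1$ is the generic one, and $b$ corresponds under the Kottwitz map to the character of $\rho$ on $Z(\Gh)^\Gamma$. In particular, $\Pi_\varphi(G)$ is in bijection with $\Irr(\Sb_\varphi)$.
\item[(3)] The character $\sum_{\rho\in\Irr(\Sb_\varphi)}\dim(\rho)\,\Theta_{\pi_\rho}$ is stable, and every stable combination of the characters in $\Pi_\varphi(G)$ is a multiple of it. The formal degrees in $\Pi_\varphi(G)$ are proportional to the numbers $\dim\rho$.
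\item[(4)] Suppose that $G_{\rm der}$ is simply connected and that $\varphi$ has finite image. For all but finitely many $\ell$, the bijection can be chosen so that the $\ell$-adic Hecke operators on $\Bun_G$ satisfy
$$T_V(\pi_\rho)\simeq\bigoplus_{\rho'\in\Irr(S_\varphi)}\pi_{\rho'}\boxtimes\Hom_{S_\varphi}(\rho',(V\circ\varphi)\otimes\rho)$$
$W_F$-equivariantly, up to a cohomological shift of each summand.
\end{itemize}
\end{thm}

Part (4) is the formula predicted by Kottwitz for the cohomology of local shtuka spaces, with the labelling of (2).

The correspondence is known for $\mathrm{GL}_n$ \cite{HT01,Hen00} and for classical groups \cite{Art13}, and it has been compared with $\pi\mapsto\varphi_\pi$ for many of these groups; see \cite{DvHKZ}. For tame $G$ and $p$ prime to the order of the Weyl group, Kaletha constructed supercuspidal packets explicitly \cite{Kal21}. Under the same hypotheses, Cotner and Feng \cite{CF26} proved that his parameters agree with $\varphi_\pi$ on inertia, and in full for maximally unramified tori. They deduced that the fibres are finite and that every supercuspidal parameter occurs after restriction to inertia. Their tool is base change of degree $\ell$ modulo $\ell$ \cite{Fen24}. For general $G$, stable combinations inside the fibres were found by Fu \cite{Fu24} and Hansen \cite{Han26}.

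\medskip
\noindent\textbf{Scope.} Theorem \ref{main} puts no condition on $p$ or on the ramification of $G$, and it uses no construction of supercuspidal representations. It covers $E_8$ over $\mathbb Q_2$, for example. We do not prove the endoscopic character identities, the vanishing of the shifts in (4), or the independence of the labelling from $\ell$.
\medskip

As in the work of Henniart \cite{Hen88} and Scholze \cite{Sch13b} on $\mathrm{GL}_n$, we climb a tower of cyclic extensions until the parameter ceases to be supercuspidal, use a Levi subgroup there, and descend. Two new ingredients make this possible for general $G$.

The first is a comparison of Higgs bundles on the Fargues--Fontaine curve with $\theta$-twisted Higgs bundles. Excursion operators are monodromy operators on the cohomology of their moduli stacks. The two stacks differ by a torsion gerbe, and we show that the stable part of the cohomology does not see this gerbe. The comparison also applies to elements of $W_F$ outside $W_E$. It therefore distinguishes the different extensions of $\varphi_E$ to $W_F$, which Theorem \ref{bc} cannot do. We borrow the regular centralizer and the homotopy argument from Ng\^o \cite{Ngo10}, in the multiplicative setting of \cite{FN11,Wan24}. The affine Weyl group action follows Lusztig and Yun \cite{Lus96,Yun11}, and the formalism of traces follows \cite{GKRV}.

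The second ingredient is an operator on sheaves on $\Bun_G$ which generalizes the degree of a line bundle. It rules out supercuspidal representations at the first level of the tower where the parameter is not supercuspidal. It was suggested by the derived Satake equivalence \cite{BF08} and by Beraldo's work \cite{Ber19}.

The paper is arranged as follows. Section \ref{notation} fixes notation and lists the results that we quote. Section \ref{torus} contains the passage from a Levi subgroup to $G$. Section \ref{traces} defines the operators on traces. Section \ref{curve} collects facts about covers of the curve, and Section \ref{comparison} proves the geometric comparison. Theorem \ref{bc} is proved in Section \ref{basechange}, and Theorem \ref{main} in Section \ref{end}.

\section{Basic notations}\label{notation}

Let $F_G$ be the splitting field of $G$, and put ${}^LG=\Gh\rtimes\mathrm{Gal}(F_G/F)$. Fix a Borel pair $(B_0,T)$ over $F$, with absolute Weyl group $W_G$. Fix $\ell\ne p$ and $L=\overline{\mathbb Q}_\ell\simeq\mathbb C$. We write $O\ni\sqrt p$ for the ring of integers of a large finite extension of $\mathbb Q_\ell$, and $\Lambda=O/\ell^k$.

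The curve $X_S$, the space $\Div^1$, the Satake sheaves $\cS_V$ and the Hecke operators $T_V$ are as in \cite{FS}. We write $i_1$ for the inclusion of the stratum of trivial bundles in $\Bun_G$. We use the six functors of \cite{Sch25}, realized with coefficients $L$, $O$ or $\Lambda$. With coefficients $\Lambda$ the sheaves are overconvergent \'etale sheaves, so stalks may be taken at geometric points of rank one.

A virtual character \emph{has parameter} $\varphi$ if all its constituents do. An \emph{elliptic character}, twisted or not, is an element of Arthur's space of elliptic tempered virtual characters. We use the following results.

\begin{itemize}
\item[(K1)] \cite[Theorems I.9.6 and X.0.1, \S X.2]{FS}, \cite[Theorem 1.1]{Sch25}. Perfect complexes on the stack $\Par_G$ of parameters act on sheaves on $\Bun_G$, extending the Hecke action. We denote this action by $*$. The map $\pi\mapsto\varphi_\pi$ is independent of $\ell$ and is class field theory for tori. It is compatible with twists, central characters, products, parabolic induction and maps inducing an isomorphism of adjoint groups. A sheaf with supercuspidal parameter is supported on the basic strata and is supercuspidal there.

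\item[(K2)] \cite[Theorem 6.5.2]{HKW}. Let $\gamma$ be strongly regular elliptic with centralizer $T_\gamma$. Its stable conjugates in all the basic $G_b(F)$, up to conjugacy, form a torsor under $X_*(T_\gamma)_\Gamma$. Write $[\lambda]$ for translation by $\lambda$. If the Schubert varieties supporting $\cS_V$ have dimension $d$ modulo $2$, then $T_V$ acts on the values of characters at these elements by $(-1)^d\sum_\lambda\dim V(\lambda)[\lambda]$.

\item[(K3)] \cite{Art96}, \cite{Han26}, \cite{HC99}. An elliptic character which is stable on the elliptic set is stable. Characters induced from stable elliptic characters of Levi subgroups separate stable orbital integrals. The part of a stable virtual character with a given parameter is stable. The constant term in the local character expansion of a supercuspidal representation is a fixed nonzero multiple of its formal degree.

\item[(K4)] \cite[\S\S2.5, 3.3]{Lab99}, \cite[I.4.12, XI.4]{MW}. Every $\phi$ has an associated $f$. For a stable tempered character $\Theta$, the formula $\BC(\Theta)(\phi)=\Theta(f)$ defines a twisted virtual character, and $\BC$ commutes with parabolic induction. It maps the stable elliptic characters onto the twisted elliptic characters which are stable on the elliptic set. If $G_{\rm der}$ is simply connected, a regular elliptic element is a norm exactly when it is killed by the finite group of characters
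$$\Omega=\ker\big(H^1(W_F,Z(\Gh))\to H^1(W_E,Z(\Gh))\big).$$

\item[(K5)] \cite[\S7.3]{Wal18}. Twisted elliptic characters are spanned by the traces of intertwining operators attached to triples $(M,\sigma,\tilde r)$, with $\sigma$ discrete and $\tilde r$ a regular element of the twisted $R$-group. Inequivalent triples are orthogonal for the elliptic inner product. Normalize this product so that twisted discrete series have norm one. Then the squared norm of the character of a triple is $|\det(1-\tilde r\mid\fa_M^G)|$ times the sum of the squared absolute values of its coefficients. In particular, an elliptic character is determined by its values on the elliptic set.

\item[(K6)] \cite{Rod75}, \cite{Kon02}, \cite{Var17}. The Whittaker multiplicity $\wh(\Theta)$ is a regular nilpotent coefficient in the local expansion of $\Theta$ at $1$. For a twisted character, the trace of $\theta$ on Whittaker functionals, also written $\wh$, is the corresponding coefficient at $\theta$.
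\end{itemize}

\section{Parameters of torus type}\label{torus}

\subsection{The statement to be proved by induction}

A parameter $\varphi$ is \emph{of torus type} if it has finite image and the identity component of $S=S_\varphi$ is a torus. Fix such a parameter. Put $\fs=\mathrm{Lie}\,S$ and $\Sb=S/S^\circ Z(\Gh)^\Gamma$. After conjugation, the centralizer of $S^\circ$ in ${}^LG$ is ${}^LM$ for a standard Levi subgroup $M$, and $\varphi$ comes from a supercuspidal parameter $\varphi_M$ of $M$. Let $S_M$ be the centralizer of $\varphi_M$. The finite group $R=S/S_M$ acts faithfully on $\fs$.

We use the same letter $\fs$ for the spectrum of the completed local ring $\cO_\fs$ at the origin. By Luna's slice theorem, the base change of $\Par_G$ to the completion of its coarse space at $\varphi$ is $[\fs/S]$. Let $D_\varphi$ be the corresponding completion of the category of sheaves on $\Bun_G$. It is equivalent to the category generated under colimits by the finite length objects with parameter $\varphi$, and we extend functors to $D_\varphi$ from those objects. Define $D^1_\varphi$ in the same way from representations of $G(F)$, and embed it in $D_\varphi$ by $i_{1!}$.

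For $\rho\in\Rep(S)$, we write $\rho$ also for the associated vector bundle on $[\fs/S]$, and $k_\rho$ for its restriction to the origin. Let $\cW_\varphi\in D^1_\varphi$ be the completion of the Gelfand--Graev representation of a Whittaker datum.

\begin{defn}
We say that $\mathbf P(G,F,\varphi)$ holds if the following are true.
\begin{itemize}
\item[(P1)] If $\rho\in\Irr(S)$ does not factor through $\Sb$, then $i_1^*(\rho*Y)=0$ for all $Y\in D^1_\varphi$.
\item[(P2)] For every Whittaker datum, $\cF\mapsto\cF*\cW_\varphi$ is an equivalence from $\Perf([\fs/\Sb])$ onto the thick subcategory of $D^1_\varphi$ generated by the completions of finitely generated projective representations. For $\rho\in\Irr(\Sb)$, it sends $k_\rho$ to an even shift of an irreducible representation $\pi_\rho$.
\end{itemize}
\end{defn}

Under (P2), the $\pi_\rho$ are exactly the irreducible representations of $G(F)$ with parameter $\varphi$, and only $\pi_1$ is generic.

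Let $\cA\in\Rep(\Sb)$ be the algebra of functions on $R$. It is the algebra of the Galois cover $[\fs/S_M]\to[\fs/S]$. Hence $\Perf([\fs/S_M])$ acts on the category of $\cA$-modules in $D_\varphi$.

\subsection{A degree operator}

\begin{prop}\label{degree}
For $\xi\in\fs$ there is an endomorphism $n_\xi(Y)$ of every $\cA$-module $Y$ in $D_\varphi$, natural in $Y$, such that
$$n_\xi(\tau*Y)=\tau*n_\xi(Y)+d\tau(\xi)\qquad(\tau\in\Irr(S_M)).$$
\end{prop}

\begin{proof}
Fix a faithful representation of $G$. Let $c=c_1^2-2c_2$ be the resulting characteristic class of $G$-bundles, and let $(\,,)$ be the resulting positive definite form on $X_*(T)$. If $\cE_0\dashrightarrow\cE_1$ is a modification at a leg $x:S'\to\Div^1$, then $c(\cE_1)-c(\cE_0)$ is canonically a class with support in the divisor $x$. The \'etale site of $X_{S'}$ is that of $S'\times\Div^1$, and $\Div^1$ is smooth of dimension one. So purity turns this class into an element of $H^2(S',x^*L(1))$, where $L(1)$ is the cyclotomic character. Cup product with it is a $W_F$-equivariant transformation $c_V:T_V\to T_V(1)[2]$.

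Fix a faithful representation $V$ of ${}^LG$. Then $\xi$ is a $W_F$-equivariant endomorphism of the bundle $V$ on $[\fs/S_M]$. For an $\cA$-module $Y$ we can therefore form the partial trace $\tr_V(\xi c_V):Y\to Y(1)[2]$. It is equivariant for the trivial action of $W_F$ on $Y$. Integrating over $\Div^1$, that is, applying $H^2(W_F,L(1))=L$, gives an endomorphism $n_\xi(Y)$.

Let $V'$ be another representation. The sheaf $\cS_{V\boxtimes V'}$ is a convolution in two orders, so the first leg gives two maps $c',c'':\cS_{V\boxtimes V'}\to\cS_{V\boxtimes V'}(1)[2]$. They agree off the diagonal of $(\Div^1)^2$. The sheaf is universally locally acyclic over $(\Div^1)^2$. By purity, $c''-c'$ is thus the Gysin image of an endomorphism $\omega$ of its restriction $\cS_{V\otimes V'}$ to the diagonal. Over each component of $\Bun_G$ we have $\omega\in\End_{\Gh}(V\otimes V')$. Fixing the second leg and integrating over the first gives
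\begin{equation}\label{commutator}
n_\xi(T_{V'}Y)=T_{V'}n_\xi(Y)+\tr_V(\xi\omega).
\end{equation}

To compute the last term, we may start from a $T$-bundle, since every component contains one, and apply the constant term along $B_0$. The class $c$ of a $B_0$-bundle depends only on its $T$-bundle. Hence $c'$ and $c''$ become triangular for the $\widehat T^{\Gamma,\circ}$-weights of $V$, and their diagonal parts are given by the same construction for $T$. Only the diagonal parts contribute to the partial trace.

For $T$ we have $c=(c_1,c_1)$. So a modification of type $\lambda$ of a bundle $\mathcal L$ has class $2(\lambda,c_1(\mathcal L))$, plus a term independent of $\mathcal L$. A previous modification of type $\mu$ adds $\mu$ to the degree of $\mathcal L$. Since $\xi$ is $\Gamma$-invariant, $\tr_V(\xi\omega)$ acts on $V'(\mu)$, up to a universal sign, by
$$2\sum_\lambda\dim V(\lambda)\,\lambda(\xi)\,(\lambda,\mu).$$
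This is $\mu(\xi')$, where $\xi\mapsto\xi'$ is an automorphism of $\mathrm{Lie}\,\widehat T$ commuting with $W_G\rtimes\Gamma$. It preserves $\fs$. After reindexing the operators $n_\xi$, the last term of \eqref{commutator} is the action of $\xi$ on $V'$.

By naturality, \eqref{commutator} passes to direct summands of the bundles $V'$, hence to all $\rho\in\Rep(S)$. For $\rho=\cA$ it shows that $n_\xi$ is $\cA$-linear. Finally, $\tau*Y$ is a summand of some $\rho*Y$.
\end{proof}

\begin{cor}\label{weights}
\textup{(a)} If $Y$ is an $\cA$-module with $\End(Y)=\cO_\fs$, then $\Hom^*(\tau*Y,Y)=0$ for all $\tau\in\Irr(S_M)$ nontrivial on $S^\circ$.

\textup{(b)} If $Y,Y'\in D_\varphi^1$ have finite length, then $\Hom^*(Y',\rho*Y)=0$ for all but finitely many $\rho\in\Irr(S)$.
\end{cor}

\begin{proof}
In (a), naturality shows that the scalar $d\tau(\xi)$ kills every morphism. In (b), the modules $\cA*Y$ and $\cA*Y'$ have finite dimensional endomorphism rings. So $n_\xi$ has finitely many eigenvalues on them, and only finitely many weights of $S^\circ$ can contribute.
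\end{proof}

\begin{prop}\label{exotic}
Let $\varphi$ be of torus type. Suppose that some virtual character $\Theta$ of $G(F)$ with parameter $\varphi$ has nonzero average $\Theta^{\rm st}$ over the elliptic stable classes. Then $\varphi$ is supercuspidal. This applies if $\varphi$ is the parameter of a supercuspidal representation.
\end{prop}

\begin{proof}
We use an averaging argument like those of \cite{Fu24,Han26}. Put $V_k=(1\oplus\widehat{\mathfrak g})^{\otimes 2k}$. By (K2), $T_{V_k}$ is positive semidefinite for the elliptic inner product, and it acts on stable functions by $\dim V_k$. Thus
$$\langle T_{V_k}\Theta,\Theta\rangle\ge\dim V_k\cdot\|\Theta^{\rm st}\|^2.$$
Representations with different cuspidal supports are orthogonal. So by Corollary \ref{weights}(b), $\langle\rho*\Theta,\Theta\rangle$ vanishes for all but finitely many $\rho\in\Irr(S)$. If $S^\circ$ is not central, each of its weights has multiplicity $o(\dim V_k)$ in $V_k$. The left side is then $o(\dim V_k)$, a contradiction. For a supercuspidal representation, $\Theta^{\rm st}\neq0$ because its local expansion has nonzero constant term, by (K3).
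\end{proof}

\subsection{Passage from the Levi subgroup}

Let $P$ be the parabolic subgroup with Levi factor $M$ which is opposite to the standard one. Write $\hat\sigma$ for the completed family of unramified twists of a supercuspidal representation $\sigma$ of $M(F)$.

\begin{prop}\label{levi}
Suppose that $\mathbf P(M,F,\varphi_M)$ holds. Then $\mathbf P(G,F,\varphi)$ holds. Moreover, if $\sigma$ corresponds to $\tau\in\Irr(\Sb_M)$, then $\Ind_P^G\hat\sigma$ corresponds up to even shift to the bundle $\Ind_{\Sb_M}^{\Sb}\tau$, compatibly with the actions of $\cO_\fs$.
\end{prop}

\begin{proof}
Let $\mathbf r:D_\varphi\to D^1_{\varphi_M}$ be the composite of $i_1^*$, the normalized Jacquet functor for $P$, and projection to $\varphi_M$.

\emph{Step 1: $\mathbf r$ commutes with the action of vector bundles on $[\fs/\Sb]$.} The functor $\mathbf r$ is the stalk at the trivial $M$-bundle of the normalized constant term $\mathrm{CT}$, defined by pullback and $!$-pushforward along $\Bun_G\leftarrow\Bun_P\to\Bun_M$. Stratify the modifications of a $P$-bundle by the degree of the induced modification of its $M$-bundle. Geometric Satake is compatible with constant terms \cite[\S\S VI.7, IX.7]{FS}. So $\mathrm{CT}(T_VY)$ acquires a finite filtration with graded pieces $T_{V_\nu}\mathrm{CT}(Y)$, where the $V_\nu$ are the weight spaces of $S^\circ$.

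This filtration is defined for any number of legs and is compatible with fusion and convolution. It is therefore preserved by all maps $T_V\to T_{V'}$ built from creation, Weil group elements and annihilation. On the graded pieces these induce the corresponding maps for $M$. They span all maps $V\to V'$ of bundles on $\Par_G$, so after completion the filtration passes to direct summands. For a summand on which $S^\circ$ acts trivially, it has a single step. This gives the required isomorphisms, compatibly with maps and tensor products.

\emph{Step 2: these bundles preserve $D^1_\varphi$.} Apply Proposition \ref{exotic} to the cuspidal support of an irreducible representation $\pi$ with parameter $\varphi$. It shows that $\pi$ is a constituent of $\Ind_P^G\sigma$ for some $\sigma$ with parameter $\varphi_M$. Since $\sigma$ is unitary, $\pi$ is a subrepresentation, so $\mathbf r(\pi)\ne0$. Thus $\mathbf r$ and $i_1^*$ have the same kernel. By Step 1 our bundles preserve this kernel. By duality they preserve its left orthogonal, which is $D^1_\varphi$.

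\emph{Step 3: $\cA$-modules in $D^1_\varphi$ are equivalent to $D^1_{\varphi_M}$.} On $[\fs/\Sb_M]$ the algebra $\cA$ is a product of copies of $\cO$ indexed by $R$. For an $\cA$-module $Y$, let $\mathbf r'(Y)$ be the summand of $\mathbf r(Y)$ indexed by $1$. The other summands are the $\mathbf r'(Y^w)$, where $Y^w$ is $Y$ with its module structure twisted by $w\in R$. The right adjoint of $\mathbf r'$ is $\Ind_P^G$, with the $\cA$-action given by Step 1 and adjunction.

The object $\mathbf r'\Ind_P^G\hat\sigma$ is a summand of the Jacquet module of $\Ind_P^G\hat\sigma$, so it is projective. On this summand, the action of $\cO_\fs$ through $\hat\sigma$ agrees with its action through the Bernstein center of $M$. By the geometric lemma it has generic length one, so the counit $\mathbf r'\Ind_P^G\hat\sigma\to\hat\sigma$ is an isomorphism.

It remains to see that $\mathbf r'$ is conservative. Normalized intertwining operators are regular and invertible at unitary points \cite[Theorem 2.1]{Art89}. They give $\cO_\fs$-linear isomorphisms $(\Ind_P^G\hat\sigma)^w\simeq\Ind_P^G\hat\sigma'$. These are $\cA$-linear. Indeed, a map between $\cA$-modules is uniquely a sum of maps which are semilinear for the elements of $R$; here the spaces of maps are torsion free over $\cO_\fs$, and $R$ acts faithfully on $\fs$. By adjunction, $\mathbf r'(Y)=0$ now implies $\mathbf r'(Y^w)=0$ for all $w$. Hence $Y=0$.

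\emph{Step 4.} By \cite[Theorem 2.2]{BH03} we have $\mathbf r'(\cA*\cW_\varphi)=\mathbf r(\cW_\varphi)=\cW_{\varphi_M}$. So the functor in (P2) becomes, on $\cA$-modules, the equivalence (P2) for $M$. Every object $Y$ is a summand of $\cA*Y$, so the functor itself is an equivalence. Under it, $\mathbf r$ is pullback to $[\fs/\Sb_M]$ and $\Ind_P^G$ is pushforward.

The shift attached to $\tau\in\Irr(\Sb_M)$ is constant on $R$-orbits, because the cohomology sheaves of a pullback are $R$-equivariant. Since $\mathbf r$ is exact and conservative, the equivalence is exact on each block up to an even shift. This proves (P2).

If $\rho$ is nontrivial on $Z(\Gh)^\Gamma$, it changes the component of $\Bun_G$. If it is nontrivial on $S^\circ$, apply Corollary \ref{weights}(a) to $\cA*\cW_\varphi$. This proves (P1).
\end{proof}

\section{Traces of Hecke operators}\label{traces}

In Sections \ref{traces}--\ref{comparison} we assume that $G_{\rm der}$ is simply connected. Let $\chi:G\to\fc=G/\!/G$ be the adjoint quotient. Everything in this section also applies to $E=F$, in which case we drop the superscript $\theta$.

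\subsection{Higgs bundles}

Let $I$ be a nonempty finite set and $V$ a representation of $({}^LG)^I$. A \emph{twisted Higgs bundle} with legs in $(\Div^1_E)^I$ is a $G$-bundle $\cE$ on $X_S\otimes_FE$ with a modification $\delta:\theta^*\cE\dashrightarrow\cE$ at the legs. Let $\cM^\theta$ be the stack of these, with a bound on the poles large enough to contain the supports of $\cS_V$ and $\cS_1$. Let $\cH^\theta(V)$ be the degree zero cohomology sheaf of the $!$-pushforward of $\cS_V$ along $\cM^\theta\to(\Div^1_E)^I$.

The $!$-pushforward of $\cS_V$ from the Hecke stack to $\Bun\times\Bun\times(\Div^1_E)^I$ is $T_{1\boxtimes V}(\Delta_!\Lambda)$, a Hecke operator for $G_E\times G_E$ applied to the diagonal. By \cite[Corollary IX.2.3]{FS}, it is pulled back from the classifying stack of $W_E^I$. Restricting to the graph of $\theta$ and integrating shows that \emph{$\cH^\theta(V)$ is the sheaf attached to a smooth $W_E^I$-module}. It is the degree zero part of the trace of the functor $T_V\theta$.

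A compact sheaf $Y$ with a $\theta$-twisted endomorphism $y$ has a class $[Y,y]\in\cH^\theta(1)$. If $Y$ is compactly induced from the trivial representation of an open pro-$p$ subgroup of $G(E)$, then $y$ is a function $\phi$. Its class $[\phi]$ is the image of $\phi$ under the open immersion $[G(E)/_\theta\,G(E)]\subset\cM^\theta$ into the stack without poles. On the trivial stratum, $\Delta_!\Lambda$ is the bimodule $C_c^\infty(G(E))$. So an excursion operator $z$ satisfies $z[\phi]=[z*\phi]$.

Let $a\in\fc(F)$ be regular elliptic, with torus $T_a$. The twisted Higgs bundles without poles whose norm has invariant $a$ form a disjoint union of copies of the classifying stack of $T_a(F)$. The copies are indexed by a torsor under $X_*(T_a)_\Gamma$. Restriction to this fibre and integration define
$${\textstyle\int_a}:\cH^\theta(1)\to\Lambda,\qquad\text{with}\quad{\textstyle\int_a}[\phi]=\SO_a(\phi).$$
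Here Haar measures are chosen to give pro-$p$ groups $p$-power volume, and $\SO_a(\phi)=0$ if $a$ is not a norm. The fibre lies over the semistable locus. So if $Y$ is supported on the neutral component, then $\int_a[Y,y]=\SO_a(\phi')$, where $\phi'$ is the Hattori--Stallings trace of $y$ on $i_1^*Y$.

\subsection{Loop operators}\label{loops}

Write $V=V_1\boxtimes V'$. Cyclicity of the trace moves $T_{V_1}$ once around $T_V\theta$. This gives an isomorphism $\rot$ between $\cH^\theta(V)$ and its pullback under the move of the first leg to the next sheet of $\Div^1_E\to\Div^1_F$. Where the image of the first leg in $\Div^1_F$ is disjoint from the images of the others, $\rot$ is induced by modifying $\cE$ by $\delta$ at that leg. If $V_1$ and $V'$ are both odd, the commutativity constraint contributes a sign $-1$ as well. Fix $w_0\in W_F$ which moves the sheets as $\rot$ does.

Let $\alpha:1\to V$ and $\beta:V\to1$ be invariant under the diagonal $\Gh$. Let $j\ge0$, let $w_1=ww_0^j$ with $w\in W_E$, and let $w_i\in W_E$ for $i\ne1$. The \emph{loop operator} of these data is
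$$t^\theta_j=\beta\circ(w_i)_{i\in I}\circ\rot^j\circ\alpha\in\End\cH^\theta(1).$$
For $j=0$ it is an excursion operator.

A $\theta$-fixed point of $\Par_{G_E}$ is a parameter $\varphi_E$ with an element $\psi\in\Gh w_0$ such that $\psi\varphi_E(\cdot)\psi^{-1}=\varphi_E(w_0\cdot w_0^{-1})$. Our data define a function on such pairs:
\begin{equation}\label{function}
\mathsf f(\varphi_E,\psi)=\big\langle\beta,\ (\varphi_E(w)\psi^j,(\varphi_E(w_i))_{i\neq1})\,\alpha\big\rangle .
\end{equation}
For $j\geq1$, the formal properties of traces \cite{GKRV} give
\begin{equation}\label{Klevel}
t_j^\theta[Y,y]=[\mathcal V*Y,\ v\otimes y],
\end{equation}
where $\mathcal V=V_1^{\otimes j}$ and $v$ is a twisted endomorphism of this bundle with trace function $\mathsf f$. Indeed, $\alpha$, $\beta$ and the $w_i$ contract to an endomorphism of $V_1$. For $j=1$, \eqref{Klevel} is then the definition of the map induced on traces by $T_{V_1}$, namely unit, cyclicity and counit. For larger $j$ one inserts the cyclic permutation of $V_1^{\otimes j}$.

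These constructions make sense over $O$ and commute with reduction to $\Lambda$. Restricting \eqref{Klevel} to the trivial stratum defines a function $t_j^\theta\phi$ on $G(E)$, up to twisted commutators. If $V_1$ is trivial on $Z(\Gh)$, then $\int_at_j^\theta[\phi]=\SO_a(t_j^\theta\phi)$.

\begin{lemma}\label{twHKW}
Let $V_1$ be irreducible, and suppose that its weights $\lambda$ satisfy $\sum_{i<r}\theta^i\lambda=0$ in $\pi_1(G)_{\Gamma_E}$. Let $h$ be the loop operator with $V'=V_1^*$, the canonical $\alpha$ and $\beta$, $j=r$ and $w_1=w_2=1$. On functions with regular elliptic support, $h$ acts on twisted orbital integrals by $\sum_\lambda\dim V_1(\lambda)[\lambda]$.
\end{lemma}

\begin{proof}
Put both legs at one point $x$. The maps $\alpha$, $\rot^r$ and $\beta$ are defined over $\fc(F)$, and they only involve chains of modifications above $x$. The cover $X\otimes E\to X$ splits near $x$, and there the norm identifies twisted Higgs bundles with Higgs bundles. The twisted and untwisted fibres over $a$ are both torsors under $\Bun_{T_a}$. An identification of these torsors therefore carries $h$ to the untwisted operator $T_{V_1}$, up to the sign $(-1)^{(r-1)d}$ from the $r-1$ additional passages of $V_1$ past $V_1^*$. Here $d$ is the parity of $V_1$. Now apply (K2), and note that $rd$ is even by the hypothesis.
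\end{proof}

\section{Covers of the curve}\label{curve}

Let $C$ be a complete algebraically closed field of characteristic $p$. Let $X$ be the schematic curve attached to $C$, with function field $K$. To \emph{enlarge} $C$ is to replace it by an extension of the same kind. By a \emph{cover} we mean a connected normal finite cover. We use GAGA for coherent sheaves freely.

\begin{lemma}\label{spread}
Let $S$ be affinoid perfectoid. Suppose that a cohomology class of a bounded below \'etale complex on $X_S$ vanishes over a geometric point $s\to S$. Then it vanishes over some $S'\to S$ whose image is open and contains the image of $s$.
\end{lemma}

\begin{proof}
Write $s$ as a cofiltered limit of rational subsets of finite dimensional perfectoid balls over $S$. These have open image, and \'etale cohomology commutes with the limit \cite[Proposition 14.9]{Sch17}.
\end{proof}

\begin{lemma}\label{riemann}
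Let $\fX$ be a root stack over $X$. For a constructible sheaf $\cF$ on $\fX$, algebraic and analytic cohomology agree in degrees $0$ and $1$.
\end{lemma}

\begin{proof}
Embed $\cF$ in a sum of direct images of constant sheaves from covers and closed points. For these the claim is GAGA for finite \'etale covers. The long exact sequence then gives injectivity and surjectivity for all $\cF$, first in degree $0$ and then in degree $1$.
\end{proof}

Put $\Sigma=\mathrm{Spd}\,\widehat{\bar F}$, a $W_F$-torsor over $\Div^1$. Let $U'$ be a nonempty open subset of a cover $X'$, \'etale over $X$. The space of untilts over $F$, together with a lift of their divisor to $U'$, is the pullback $Y'$ of $U'$ to the $\Z$-cover $Y_C$ of the adic curve. Let $\Sigma'\to\Sigma\times\mathrm{Spa}\,C$ be the analogous space of lifts.

\begin{lemma}\label{connected}
The adic space of $U'$ is connected, so each component of $Y'$ surjects onto it. Suppose that $X'$ is defined over $E$ and remains connected over every finite extension of $E$. Then $\Sigma'$ has $r$ components, which $W_F/W_E$ permutes simply transitively.
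\end{lemma}

\begin{proof}
The adic space of $X'$ is connected by GAGA. So it suffices to show that small punctured neighbourhoods of a closed point are connected. On $X$, such a neighbourhood is the image of a perfectoid disc minus a closed set of classical points, which is connected. Near a point of $X'$, the cover is given by $z^d=\varpi$ for a uniformizer $\varpi$. If it were disconnected over a punctured neighbourhood, then $\varpi$ would have a root of order $d'>1$ there. Gluing along this root would give a $d'$-th root of $\cO(1)$, which is impossible.

The part of $\Sigma'$ where the two $E$-structures agree is a $W_E$-torsor over $U'$. Its finite quotients are connected by the first assertion. Hence so are its quotients by open subgroups of inertia, which are $\Z$-covers with connected finite quotients. Now take an open and closed subset of the torsor. The largest normal subgroup of inertia preserving one of its fibres is open and locally constant on the base. It is thus constant, and the subset comes from one of these quotients.
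\end{proof}

Fargues conjectured that $K$ is a $C_1$ field \cite{Far20}; see \cite{Bar22} for results away from $p$. The following weak form suffices here.

\begin{lemma}\label{tsen}
Let $\cF$ be a finite Galois module and $H$ a torus over $K$.
\begin{itemize}
\item[(a)] Every class in $H^2(K,\cF)$ or $H^1(K,H)$ vanishes after enlarging $C$.
\item[(b)] For finitely many closed points $x$, the group $H(K)$ is dense in $\prod H(K_x)$, and $H^1(K,\cF)\to\prod H^1(K_x,\cF)$ is surjective.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We use a Borsuk--Ulam argument. Suppose that $F$ contains $\mu=\mu_{\ell'}$ for a prime $\ell'\nmid pd$. We claim that $m$ forms of degree $d$ in $m'>m$ variables over $K$ have a common nontrivial zero after enlarging $C$.

Clear denominators. If the claim fails, the forms define a map from the punctured Banach--Colmez space of $\cO(k)^{m'}$ to that of $\cO(dk+c)^m$, for a constant $c$ and all large $k$. The map is equivariant for an automorphism of $\mu$. The Banach--Colmez space of a bundle of positive slopes and degree $g$ is acyclic and smooth of dimension $g$ \cite[II.3.5, V.2.1]{FS}. So the punctured space has the $\mathbb F_{\ell'}$-cohomology of a sphere of dimension $2g-1$. The group $\mu$ acts freely, and the quotient has finite cohomological dimension. By the Hochschild--Serre sequence, $H^i(\mu,\mathbb F_{\ell'})$ injects into the cohomology of the quotient for $i<2g$, but not for $i=2g$. Our map therefore forces $m'k\le m(dk+c)$, which is false for large $k$.

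By iteration we get a filtered family of enlargements, with union of function fields $K_\infty$, such that the claim holds over $K_\infty F'$ without enlargement, for all finite $F'/F$. Suppose that a finite extension of $K_\infty$ has a central division algebra whose degree $d>1$ is a power of a prime $t$. Let $q$ be the order of the residue field of $F$. The numbers $(q^f-1)/(q-1)$, for $f$ prime, are pairwise coprime. So some unramified $F'/F$ of prime degree $f\ne t$ contains $\mu_{\ell'}$ with $\ell'\nmid pt$. The algebra stays a division algebra over $F'$, but by the claim its reduced norm has a nontrivial zero. This contradiction shows that $K_\infty$ has cohomological dimension at most one, and (a) follows.

(b) Write $H$ as a quotient of an induced torus by a torus, and $\cF$ as a quotient of a sum of modules induced from roots of unity. Since $K_x$ has cohomological dimension one, both claims reduce to weak approximation for $\mathbb G_m$.
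\end{proof}

\begin{lemma}\label{divisible}
Let $x,x_0\in U'$ be closed points and let $N\geq1$. After enlarging $C$, the line bundle $\cO(x-x_0)$ on $X'$ is an $N$-th power.
\end{lemma}

\begin{proof}
Let $x$ vary over a component of $Y'$. The locus where the assertion holds contains a point above $x_0$. It is open by Lemma \ref{spread}, applied to the Chern class in $H^2(\mu_N)$. We show that it is closed.

Choose $k$ so that every line bundle of degree $k$ on $X'$ has a section; it is enough that its direct image have positive degree. At a geometric point, the assertion says that there are an ideal $\mathcal I\subset\cO_{X'}$ of colength $k$ and a nonzero $\cO_{X'}$-multilinear map
$$\mathcal I^{\otimes N}\to\cO(x-x_0-Nkx_0).$$
Regard all these sheaves as vector bundles on $X_S$. The ideals form a closed subspace of a proper space of bounded modifications. Nonzero maps modulo $F^\times$ form a proper space \cite[Proposition II.2.16]{FS}, in which multilinearity is a closed condition. So our locus is the image of a proper map.
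\end{proof}

\section{Comparison of the two traces}\label{comparison}

Put $n=|W_G|$, $N=nr$ and $e=N^2$, and assume that $\ell\nmid pN[F_G:F]$. The data $(V,\alpha,\beta,(w_i))$ of a twisted loop operator also define untwisted loop operators $t_j$ over $F$, for every $j\ge0$.

\begin{thm}\label{compare}
Let $\phi$ and $f$ be associated $O$-valued functions with regular elliptic support, and let $a\in\fc(F)$ be regular elliptic.
\begin{itemize}
\item[(a)] If $w_1\in W_E$, then $\int_at^\theta_0[\phi]=\int_at_0[f]$ in $\Lambda$.
\item[(b)] If $w_1\in W_Ew_0$ and $V_1$ is trivial on $Z(\Gh)$, then $\int_at_1^\theta[\phi]=\int_at_j[f]$ in $\Lambda$ for some $j\ge0$.
\end{itemize}
\end{thm}

\subsection{The base}

By Lemma \ref{tsen}, after enlarging $C$, the $\Z/r$-cover $X\otimes E\to X$ lifts to a possibly ramified $\Z/N$-cover $X'\to X$. We may arrange that $X'\to X\otimes E$ is totally ramified at some point. Then $X'$ remains connected over all finite extensions of $E$. Choose distinct points $y_1,\dots,y_m\in X$ which include the branch points. Let $U'$ be the preimage of their complement.

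Let $B\subset(\Sigma')^I$ be the open subspace on which the lifts of two legs agree wherever their divisors on $X_S$ meet. Over $B$, the sum $D\subset X_S$ of the legs has a lift to $X'$. Both $\cH^\theta(V)$ and $\cH(V)$ pull back to sheaves which are constant on the components of $B$.

By Lemma \ref{connected}, one leg can be moved freely in its component of $\Sigma'$ while the others stay fixed. Let $b_0=(\sigma,x')_{i\in I}$ be a diagonal $C$-point, and put $b_1=(w_i\sigma,x')_{i\in I}$. In case (a), the operator $(w_i)$ is transport from $b_0$ to $b_1$ inside $B$. In case (b), we transport from $b_0$ to a point $b'$ at which the first leg is disjoint from the others. There we apply $\rot$ and move the lift of this leg to the next sheet of $X'$. Then we transport to $b_1$.

Let $A\to B$ be the space of maps $a:X_S\setminus D\to\fc$ with bounded poles. It is closed in a Banach--Colmez space. For a suitable bound, $\chi$ and the norm define maps from $\cM$ and $\cM^\theta$ to $A$. Let $\mathcal K$ and $\mathcal K^\theta$ be the $!$-pushforwards of $\cS_V$ to $A$.

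For a geometric point $a$ of $A$, call a point $x\notin D$ \emph{good} if the number of roots trivial on $a(x)$ takes its generic value. The other points outside $D$ are zeros of the first nonzero coefficient of the Weyl discriminant polynomial of $a$. Their number is thus bounded in terms of $V$. We take $m$ larger than this bound, so that some $y_j$ is always good.

\subsection{The gerbe}\label{gerbe}

Let $J\to\fc$ be the regular centralizer \cite{Ngo10,FN11,Wan24}. It is smooth and commutative, it acts naturally on all pairs consisting of a $G$-torsor and an automorphism, and it has a tautological section $\gamma$. Its fibre at the class of a semisimple element $s$ is the product of a vector group and the center of the centralizer of $s$. Hence $\gamma^n$ lies in the fibrewise identity component $J^\circ$, and multiplication by $N$ on $J^\circ$ is \'etale and surjective.

Let $\fX$ be the root stack of order $e$ of $X$ along the $y_j$. Let $S\to A$ be affinoid, and let $\jmath$ be the inclusion of the complement of $D$. We omit $a^*$ from the notation.

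A local section of $X_S\otimes E\to X_S$ which passes through the lifted legs identifies twisted Higgs bundles with Higgs bundles, by restricting the norm to that section. This identification respects the modifications at the legs, hence the Satake sheaves. Two such sections differ by a section of $\jmath_!\Z/r$. A lift $k\in\jmath_!\Z$ of the difference gives an isomorphism between the two identifications, namely the $k$-fold iterate of $\delta$. Replacing $k$ by $k+r$ multiplies this isomorphism by $\gamma$. Thus the sections form a $\jmath_!\Z/r$-torsor $\kappa$, and twisted Higgs bundles are Higgs bundles twisted by the gerbe of lifts of $\kappa$ to $\jmath_!\Z$, where $r\in\Z$ acts by $\gamma$.

We reduce this gerbe to the torsion sheaf $\cZ=\jmath_!J^\circ[N]$. On $\fX_S$, the cover $X'$ and the lifted legs define a $\jmath_!\Z/N$-torsor $\kappa'$ lifting $\kappa$. Put
$$\widetilde\Delta=\{(k,c)\in\Z\times J^\circ: c^N=\gamma^{nk}\},\qquad\Delta=\widetilde\Delta/\langle(N,\gamma^n)\rangle.$$
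Then $\Delta$ is an extension of $\Z/N$ by $J^\circ[N]$. Let $\mathcal G$ be the $\cZ$-gerbe of lifts of $\kappa'$ to $\jmath_!\Delta$.

An object of $\mathcal G$ lifts locally to a $\jmath_!\widetilde\Delta$-torsor. The first component of this torsor identifies the two kinds of Higgs bundles. We compose this identification with twisting by the inverse of the second component. The automorphism $(N,\gamma^n)$ acts trivially on the composite, which therefore depends only on the object of $\mathcal G$.

Push $\mathcal G$ forward to the schematic curve, and pull it back to the \'etale site of the adic curve $X_S$. Let $Q$ be the v-sheaf on $A$ associated with its global sections. Define $\cP$ in the same way from $\cZ$-torsors. These sections have no automorphisms, because $D$ meets every fibre. The group $\cP$ is killed by $N$. It acts by twisting on Higgs bundles on $\fX_S$, without changing them near the legs. Points of $Q$ give isomorphisms from Higgs bundles to twisted Higgs bundles on $\fX_S$, compatibly with $\cP$.

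\begin{prop}\label{torsor}
At each geometric point of $A$, the gerbe $\mathcal G$ is trivial after enlarging the field. Consequently $Q$ is a $\cP$-torsor for the v-topology.
\end{prop}

\begin{proof}
The second assertion follows from the first and Lemma \ref{spread}.

The gerbe comes from the root stack of order $N$. By Lemma \ref{tsen}(a), we may assume that its class is a sum of classes with support at closed points. At an ordinary point $x$, the group of such classes is $H^1(K_x,\cZ)$. At $y_j$ there is an exact sequence
$$H^1(K_{y_j},\cZ)\to H^2_{y_j}(\cZ)\to H^2(\mu_N,\cZ_{y_j}).$$
Inflation to $\mu_e$ kills the last group. So on $\fX$ the class is a sum of boundaries of elements of the groups $H^1(K_x,\cZ)$. By Lemma \ref{tsen}(b), we may assume that all the points $x$ which occur are good.

Let $H$ be the maximal torus of the generic fibre of $J^\circ$. Let $X''$ be the cover which splits $H$; it is \'etale over the good points. A class at a good point is the trace of $\lambda\otimes c_1(\cO(x''))$, for some $\lambda\in X_*(H)$ and some point $x''\in X''$ above it. By Lemma \ref{divisible}, we may replace $x''$ by a point above a good $y_j$. The class is then the boundary of the Kummer torsor of a uniformizer at $y_j$. This torsor extends over the root stack, so the class vanishes on $\fX$.
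\end{proof}

\subsection{A lattice action}

The group $G$ splits over the completed local ring at $y_j$. Let $z_j$ be an $e$-th root of a uniformizer there. Put $\bX=X_*(T)^m$, so that $\bX\otimes\mathbb R$ is an apartment of $\prod_jG((z_j))$. A facet $\ff$ defines a parahoric group scheme $G_\ff$ on $\fX$, equal to $G$ away from the $y_j$. Let $\cM^\ff\to A$ be the stack of Higgs bundles for $G_\ff$.

For an alcove $\fa$, reduction at the $y_j$ attaches to a point of $\cM^\fa$ an element $t\in T^m$ and a \emph{type} in $\Hom(\mu_e,T)^m=\bX/e$. The $G_\fa$-torsors of a given type form a $(G/B_0)^m$-bundle over $\Bun_G$, and these stacks smoothly cover those for the other facets. So all the $!$-pushforwards below are defined. Let $\mathcal K^\fa$ be the $!$-pushforward of $\cS_V$ from $\cM^\fa$ to $A$.

The map $\chi^*J\to G_\ff$ is defined on the generic fibre and on the regular semisimple locus. The complement has codimension two, so the map extends. Thus $\cP$ acts on every $\cM^\ff$.

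Let $\ff$ lie in the closure of $\fa$. Let $L_\ff$ be its reductive quotient, with Borel subgroup $B_\fa$. The map $\cM^\fa\to\cM^\ff\times T^m$ is pulled back from the map of algebraic stacks
\begin{equation}\label{springer}
[B_\fa/B_\fa]^{\mu_e}\to[L_\ff/L_\ff]^{\mu_e}\times T^m,
\end{equation}
where the superscript denotes equivariant objects. This is a disjoint union of Grothendieck--Springer maps for reductive subgroups of maximal rank. So the direct image of $\Lambda$ is the intermediate extension of its restriction to regular $t$. Over regular $t$, the source is $[T^m/T^m]^{\mu_e}$ for every $\fa$.

We obtain canonical isomorphisms between the $\mathcal K^\fa$ for the alcoves around $\ff$. They are transitive and compatible with change of $\ff$, as one checks over regular $t$. Since the apartment is simply connected, they identify all the $\mathcal K^\fa$. Conjugation by $w\in\bX\rtimes W_G^m$ also identifies $\cM^\fa$ with $\cM^{w\fa}$. So $\bX\rtimes W_G^m$ acts on $\mathcal K^\fa$. The operator $\tau_\lambda$ of $\lambda\in\bX$ preserves $t$ and shifts the type by $\lambda$. The action is natural in $\cS_V$ and commutes with base change on $A$.

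The group $\cP$ acts on both sides of \eqref{springer} through the Picard stack of $\mu_e$-equivariant $J^\circ[N]$-torsors, which is \'etale over $\fc^m$. The argument above applies equally to the quotients by this stack. Hence the action is defined on the complex $\bar{\mathcal K}$ on $[A/\cP]$ to which $\mathcal K^\fa$ descends.

\begin{lemma}\label{homotopy}
Let $(a,t)$ be a geometric point of $A\times T^m$, and let $\mathfrak p$ be a $\jmath_!J^\circ$-torsor on the root stack at $a$. Then twisting by $\mathfrak p$ acts on $H^*_c(\cM^\fa_{a,t},\cS_V)$ as $\tau_\lambda$ for some $\lambda\in\bX$.
\end{lemma}

\begin{proof}
Let $L_t$ be the centralizer of $t$. We first show that if $\lambda$ is central in $L_t$, then $\tau_\lambda$ is induced by regluing along $\lambda(z)$. By Hensel's lemma, a point of $\cM^\fa_{a,t}$ has a canonical reduction to $L_t\cap G_\fa$ on the formal discs. A minimal gallery from $\fa$ to $\fa+\lambda$ crosses only walls of roots which are nontrivial on $t$. For such a wall, the two sources in \eqref{springer} are isomorphic over $t$. So the wall crossing comes from an isomorphism of stacks, which preserves the reduction. The claim follows.

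We may enlarge the field. The generic fibre of $J^\circ$ is the product of the torus $H$ and a vector group. By Lemma \ref{tsen}(a), $\mathfrak p$ has a rational section. So twisting by $\mathfrak p$ is regluing along finitely many local elements. At $y_j$ this element is $\lambda_j(z_j)g_{y_j}$ with $(\lambda_j)$ central in $L_t$. Elsewhere it is $g_x$. In all cases $g_x\in J^\circ(K_x)$. By Lemma \ref{tsen}(b), we may assume that the $H$-component of $g_x$ is close to $1$ at the legs, at the $y_j$, and at the points which are not good.

Regluing preserves the Higgs bundle on each formal disc, hence it preserves $\cS_V$. So a connected family of regluing data acts on cohomology by a constant automorphism. The families $\exp(u\log g)$, for $u\in\mathbb B^+_{\rm dR}$, remove the vector components and the components close to $1$. Apart from the $\lambda_j(z_j)$, there remain modifications by cocharacters of $H$ at good points $x''$ of the splitting cover. By Lemma \ref{connected}, each $x''$ moves in a connected family to a point above a good $y_j$. The first paragraph now applies.
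\end{proof}

\subsection{The comparison map}

Fix the dominant alcove $\fa$ at the origin. Put $\sR=\Lambda[\bX]$, and let $\fm$ be the maximal ideal containing the augmentation ideal. The ring $\sR$ is countable. So we can form a localization $\bar{\mathcal K}_\fm$ as a sequential colimit along elements of $\sR\setminus\fm$, naturally in $\cS_V$.

By Lemmas \ref{riemann} and \ref{homotopy}, a point of $\cP$ acts on $H^*_c(\cM^\fa_{a,t},\cS_V)$ as some $\tau_\lambda$, and $\tau_\lambda^N=1$ there. The element $1+\tau_\lambda+\dots+\tau_\lambda^{N-1}$ is a unit in $\sR_\fm$. Therefore $\cP$ acts trivially on the cohomology sheaves of $\bar{\mathcal K}_\fm$.

View $\bar{\mathcal K}_\fm$ as a complex of $\Lambda[\cP]$-modules on the v-site of $A$. Since $N$ is invertible, $\Lambda$ is flat over $\Lambda[\cP]$. So $\bar{\mathcal K}_\fm$ maps isomorphically to its coinvariants; in other words, it is pulled back from $A$. Its twist by the torsor $Q$ is thus canonically isomorphic to it:
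\begin{equation}\label{iso}
\mathcal K^{\fa,\theta}_\fm\simeq\mathcal K^\fa_\fm .
\end{equation}
Here $\mathcal K^{\fa,\theta}$ is defined by twisted Higgs bundles for $G_\fa$.

The part of $\cM^\fa$ of type zero classifies Higgs bundles on $X_S$ with invariant Borel reductions at the $y_j$. The group $W_G^m$ acts on its cohomology by the Springer action, with invariants $\mathcal K$. Put $\sR_0=\Lambda[e\bX]^{W_G^m}$, with augmentation ideal $I_0$. Then $\mathcal K$ is an $\sR_0$-linear summand of $\mathcal K^\fa$. In the same way, $\mathcal K^\theta$ is a summand of $\mathcal K^{\fa,\theta}$.

The ring $\sR/I_0\sR$ is finite, so its localization at $\fm$ is a direct factor. Let $\cH^\fa(V)$ be the degree zero pushforward of $\mathcal K^\fa$ to $B$. From \eqref{iso} we get a map of sheaves on $B$,
$$\Phi:\cH^\theta(V)\to\cH^\fa(V)_\fm\to(\cH^\fa(V)/I_0)_\fm\subset\cH^\fa(V)/I_0\to\cH(V)/I_0 .$$
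We multiply it by the unit $|\bX/e|$. The ring $\sR_0$ acts by endomorphisms of a constant sheaf, so the target is constant on the components of $B$. Hence \emph{$\Phi$ commutes with transport}. By naturality it also commutes with $\alpha$ at $b_0$ and with $\beta$ at $b_1$.

\begin{lemma}\label{unit}
Let $V=1$. Then $\int_a$ factors through $\cH(1)/I_0$, and $\int_a\Phi=\int_a$ for regular elliptic $a$. Moreover $\Phi[\phi]=[f]$.
\end{lemma}

\begin{proof}
Over $a$, all our stacks are disjoint unions of classifying stacks of $T_a(F)$. The $\tau_\lambda$ and the points of $Q$ permute these, inducing the identity on $T_a(F)$. So they preserve the integral. Recording the integral over each type separately gives an $\sR$-linear map to $\Lambda[\bX/e]$. The idempotent of the factor at $\fm$ acts on $\Lambda[\bX/e]$ by averaging. Given our normalization, this proves $\int_a\Phi=\int_a$.

The classes $\Phi[\phi]$ and $[f]$ both come from compactly supported sections of $H^0(\mathcal K)/I_0$ over the regular elliptic part of $\fc(F)$. The stalk of this sheaf at $a$ is $\Lambda[X_*(T_a)_\Gamma]/I_0$. It is a quotient of the local ring $\Lambda[e\bX]/I_0$. It is also a quotient of the group ring of $X_*(T_a)_\Gamma$ modulo central cocharacters. That group is finite of order prime to $\ell$, because $a$ is elliptic. So $\int_a$ identifies the stalk with $\Lambda$, and the two sections agree.
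\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Part (a) follows from Lemma \ref{unit}, since $\Phi$ commutes with $\alpha$, transport and $\beta$.

For (b) we must also study $\rot$ at $b'$. Let $\mathfrak t$ be the $\jmath_!\Z$-torsor which is the boundary of the section $1$ along the first leg. The untwisted operator $\rot$ is twisting by the $\jmath_!J$-torsor $\gamma^{\mathfrak t}$. Moving the lifted leg to the next sheet changes $\kappa'$ by $\mathfrak t$. The twisted operator $\rot$ is the isomorphism of the two gerbes of lifts which is given by $\mathfrak t$ itself.

Let $\widetilde\cP$ be the group of $\jmath_!\widetilde\Delta$-torsors lifting multiples of $\mathfrak t$. It is an extension of $\Z$ by $\cP$, and its fibre over $1$ is the difference of the two torsors $Q$. It acts on the $\cM^\ff$ through $\widetilde\Delta\to J^\circ$. Away from the first leg its points are $J^\circ[N]$-torsors. So the construction of $\bar{\mathcal K}_\fm$ is equivariant for $\widetilde\cP$, and $1\in\widetilde\cP/\cP$ defines an automorphism $u$ of $\mathcal K^\fa_\fm$. By \S\ref{gerbe}, the isomorphisms \eqref{iso} carry the twisted $\rot$ to $u$. Since $(N,\gamma^n)\in\widetilde\Delta$, we have $u^N=\rot^n$, where $\rot$ is now the untwisted operator.

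By Proposition \ref{torsor} and Lemma \ref{homotopy}, $u$ acts on the stalk at $(a,t)$ as some $\tau_\lambda$. So all stalks vanish after inverting the elements $u-\tau_\lambda$ of $\sR_\fm[u]$. Localization is exact and commutes with $!$-pushforward. By the Leray spectral sequence, $\cH^\fa(V)_\fm$ also vanishes after inverting these elements.

Hence $u$ is locally unipotent on $(\cH^\fa(V)/I_0)_\fm$, and its orbit on any given vector has $\ell$-power order. Since $\ell\nmid N$, it agrees on that vector with a power of $u^N$, so with some $\rot^j$. The untwisted $\rot$ commutes with the projection to $\cH(V)/I_0$ and with transport. Apply this to the transport of $\alpha[\phi]$, and conclude as in (a).
\end{proof}

\section{Base change}\label{basechange}

By (K1), we may choose $\ell$ as in Section \ref{comparison}. We apply Theorem \ref{compare} for all $k$, and extend the result to $L$ by linearity.

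\begin{proof}[Proof of Theorem \ref{bc}]
We claim that if a stable tempered character $\Theta$ has parameter $\varphi$, then $\BC(\Theta)$ has parameter $\varphi_E$. The theorem follows from the claim by (K3) and (K4).

By parabolic induction we may assume that $\Theta$ is elliptic. By inflation to a $z$-extension we may assume that $G_{\rm der}$ is simply connected. Let $z$ be an excursion operator over $E$, and let $\phi$ and $f$ be associated, with regular elliptic support. The functions $z*\phi$ and $b(z)*f$ are cuspidal. By Theorem \ref{compare}(a) they are associated. Hence
$$\BC(\Theta)(z*\phi)=\Theta(b(z)*f)=z(\varphi_E)\,\BC(\Theta)(\phi).$$
So the elliptic character $(z-z(\varphi_E))\BC(\Theta)$ vanishes on the elliptic set, and it is zero by (K5). Excursion operators separate semisimple parameters, which proves the claim.
\end{proof}

The next result is the refinement which sees $W_F$. We again assume that $G_{\rm der}$ is simply connected.

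\begin{prop}\label{labels}
Let $\varphi_E$ be of torus type. Let $\Theta$ be a stable elliptic character whose parameter $\varphi'$ extends $\varphi_E$. Let $t_1^\theta$ be as in Theorem \ref{compare}(b), with function $\mathsf f$ as in \eqref{function}. For all $\phi$ with regular elliptic support,
$$\BC(\Theta)(t_1^\theta\phi)=\mathsf f(\varphi_E,\varphi'(w_0))\cdot\BC(\Theta)(\phi).$$
\end{prop}

\begin{proof}
Choose an associated $f$ with regular elliptic support. The parameters on which a cuspidal function has nonzero trace lie in finitely many orbits under twisting by unramified characters of $G(F)$. Conversely, a function with this property is cuspidal, since the parameters in an induced series form a larger family. Loop operators commute with excursion operators. So $t_1^\theta\phi$ and the $t_jf$ are cuspidal.

Choose an excursion operator $z$ over $E$ with $z(\varphi_E)\neq0$, such that $b(z)$ vanishes on those orbits for $f$ which contain no extension of $\varphi_E$. By adding legs we multiply our operators by $z$. This multiplies both sides of the desired identity by $z(\varphi_E)$.

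Now let $\Theta'$ be any stable elliptic character with a single parameter $\varphi''$, and suppose that $\Theta'(t_jf)\ne0$ for some $j$. Then $\varphi''$ is a twist of an extension of $\varphi_E$. It is supercuspidal by Proposition \ref{exotic}. Thus the representation ring of the finite group $\Sb_{\varphi''}$ acts on the virtual characters with this parameter. By (K2), $V$ acts on $\Theta'$ by $\dim V$ whenever $V$ is trivial on $Z(\Gh)$. So the ring acts on $\Theta'$ by evaluation at $s=1$. By \eqref{Klevel}, $t_j$ acts through the function $s\mapsto\langle\beta,(\varphi''(w_1)s^j,\dots)\alpha\rangle$. Therefore $\Theta'(t_jf)$ is independent of $j$.

By (K3), the stable orbital integrals of $t_jf$ are independent of $j$. Theorem \ref{compare}(b) now shows that $t_1^\theta\phi$ and $t_0f$ are associated. Evaluate $\Theta$ on $t_0f$.
\end{proof}

\section{Proof of the main theorem}\label{end}

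\subsection{Cyclic descent}

\begin{prop}\label{descent}
Assume that $G_{\rm der}$ is simply connected and that $\ell$ is as in Section \ref{comparison}. Let $\varphi$ be supercuspidal with finite image. Then $\varphi_E$ is of torus type, and $\mathbf P(G,E,\varphi_E)$ implies $\mathbf P(G,F,\varphi)$.
\end{prop}

\begin{proof}
Put $S=S_{\varphi_E}$, $Z_E=Z(\Gh)^{\Gamma_E}$ and $\psi_0=\varphi(w_0)$. Conjugation by $\psi_0$ has order dividing $r$ on $S$, and its group of fixed points is $S_\varphi$. An automorphism of finite order of a nontrivial connected semisimple group has a fixed group of positive dimension. So $S^\circ$ is a torus. Fix a Whittaker datum over $F$, and use over $E$ the $\theta$-invariant datum obtained from it by the trace.

\emph{Step 1: the twisted elliptic characters.} The equivalence (P2) over $E$ is $\theta$-equivariant, by transport of structure. So extensions $\tilde\rho$ of $\rho\in\Irr(\Sb)$ to $\Sb\rtimes\Z/r$ correspond to extensions $\tilde\pi_\rho$ of $\pi_\rho$ to $G(E)\rtimes\langle\theta\rangle$. This identifies the twisted characters with parameter $\varphi_E$ with the $\Sb$-invariant functions on the coset $\Sb\psi_0$. For a class $c$ in this coset, put
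$$\Theta_c=\sum_\rho\overline{\tr\tilde\rho(c)}\;\Theta_{\tilde\pi_\rho},$$
where the sum is over the $\psi_0$-stable $\rho$. Then $\wh(\Theta_c)=1$. The sum of the squared absolute values of the coefficients is $|Z_{\Sb}(c)|$.

Call $c$ \emph{elliptic} if its fixed space on $\fs$ is $\mathrm{Lie}\,Z(\Gh)^\Gamma$. We use the notation of Section \ref{torus} over $E$. By the last assertion of Proposition \ref{levi}, the commuting algebra of $\Ind_P^G\sigma$ has dimension equal to the order of the stabilizer of $\tau$ in $R$. So this stabilizer is the $R$-group of $\sigma$. The normalized operator of a twisted $R$-group element $\tilde r$ extends to $\Ind_P^G\hat\sigma$, where it is semilinear for the action of $\tilde r$ on $\fs$. Hence its twisted character corresponds to a function supported above the conjugates of $\tilde r$.

By (K5), the $\Theta_c$ with $c$ elliptic therefore form a basis of the elliptic characters with parameter $\varphi_E$, and
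\begin{equation}\label{norm}
\|\Theta_c\|^2=|Z_{\Sb}(c)|\cdot|\det(1-c\mid\fs/\mathrm{Lie}\,Z_E)|=|Z_{S/Z_E}(\psi)|.
\end{equation}
Here $\psi\in S\psi_0$ is any lift of $c$. Since $c$ is elliptic, all lifts are conjugate modulo $Z_E$.

Suppose that the function $\mathsf f$ of a loop operator is invariant under $\psi\mapsto z\psi$ for $z\in Z_E$. By \eqref{Klevel}, (P1) and (P2), the operator multiplies functions on $\Sb\psi_0$ by the average of $\mathsf f$ over the fibres of $S\psi_0\to\Sb\psi_0$. For elliptic $c$, it thus acts on $\Theta_c$ by $\mathsf f(\varphi_E,\psi)$.

\emph{Step 2: the class of $\psi_0$.} From now on $c$ is the class of $\psi_0$. It is elliptic. Since $\psi_0^r=\varphi_E(w_0^r)$, the operator $h$ of Lemma \ref{twHKW} acts on $\Theta_c$ by $\dim V_1$. The $\theta$-conjugacy classes in $G(E)$ above a regular elliptic norm $a$ form a torsor under a finite group, the kernel of $X_*(T_a)_\Gamma\to\pi_1(G)_{\Gamma_E}$. The weights of the representations allowed in Lemma \ref{twHKW} generate this group. A function fixed by all the corresponding averages is constant. So $\Theta_c$ is stable on the elliptic set, and by (K4) it lies in the image of $\BC$.

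Let $\mathrm{SD}_\varphi$ be the space of stable virtual characters of $G(F)$ with parameter $\varphi$. Let $\Omega_\varphi\subset\Omega$ be the stabilizer of $\varphi$. By (K4), $\BC$ factors on stable elliptic characters through the average over $\Omega$, and it is injective on the invariants. By Theorem \ref{bc}, only extensions $\varphi'$ of $\varphi_E$ contribute to the invariant preimage of $\Theta_c$.

The functions $\mathsf f$ in Proposition \ref{labels} separate the semisimple $S$-orbits in $S\psi_0/Z_E$. By that proposition and Step 1, $\BC$ sends the stable elliptic characters with parameter $\varphi'$ into the line of $\Theta_{c'}$, where $c'$ is the class of $\varphi'(w_0)$. We have $c'=c$ exactly when $\varphi'$ is conjugate to a twist of $\varphi$ by $\Omega$. We conclude that
\begin{equation}\label{line}
\BC:\mathrm{SD}_\varphi^{\Omega_\varphi}\xrightarrow{\ \sim\ }L\,\Theta_c .
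\end{equation}
Let $\Theta$ be the preimage of $\Theta_c$.

\emph{Step 3: two invariants of $\Theta$.} For small $Y\in\mathrm{Lie}\,G(F)$, the value of $\BC(\Theta)$ at $\exp(Y)\theta$ is $\Theta(\exp(rY))$. A stable character has the same multiplicity for all Whittaker data. So by (K6), $\wh\circ\BC$ is a constant multiple of $\wh$.

Next consider an elliptic stable class of norms. The number of $\theta$-conjugacy classes above it, divided by the number of conjugacy classes in it, is $|\ker(H^1(F,G)\to H^1(E,G))|$. This does not depend on the class. So $\BC$ scales the elliptic inner product on $\Omega$-invariant stable characters by a constant.

Both constants can be read off from the Steinberg character. Its base change is the twisted Steinberg character, and its average over $\Omega$ has squared norm $|\Omega|^{-1}$. So the constants are $1$ and $|\Omega|$. The average of $\Theta$ over $\Omega$ has squared norm $\|\Theta\|^2|\Omega_\varphi|/|\Omega|$. Hence $\|\Theta_c\|^2=|\Omega_\varphi|\,\|\Theta\|^2$. Compare this with \eqref{norm}, using the exact sequence
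$$1\to\Sb_\varphi\to Z_{S/Z_E}(\psi_0)\to\Omega_\varphi\to1.$$
We obtain
\begin{equation}\label{invariants}
\wh(\Theta)=1,\qquad\|\Theta\|^2=|\Sb_\varphi|.
\end{equation}

\emph{Step 4: the packet.} Near $\varphi$, the stack $\Par_G$ is the product of the classifying stack of $S_\varphi$ and the formal space of unramified twists. Restrict to the closed point of the second factor. Then $\Rep(\Sb_\varphi)$ acts on the semisimple category of sums of shifts of members of $\Pi_\varphi(G)$.

First ignore the shifts. By \cite{Ost03}, $\Pi_\varphi(G)$ is a union of orbits $o$. Each orbit is the set of irreducible projective representations of a subgroup $S_o\subset\Sb_\varphi$ for some cocycle, and the action is by tensor product. Let $n_\pi$ be the dimension attached to $\pi$, and put $\Theta_o=\sum_{\pi\in o}n_\pi\Theta_\pi$. Then $\|\Theta_o\|^2=|S_o|$.

Let $A_\rho$ be the matrix of multiplicities of $\rho*(-)$ on $o$. Let $A_\rho^\pm$ be the same matrix with each term counted with the sign of its shift. The positive vector $(n_\pi)$ is an eigenvector of $A_\rho$ and of its transpose, with eigenvalue $\dim\rho$. Taking constant terms of local expansions in (K2), and using (K3), we see that $T_V$ multiplies the formal degree by $\dim V$ whenever $V$ is trivial on $Z(\Gh)$. So the formal degree factors through evaluation at $s=1$. It is thus a positive left eigenvector of $A^\pm_\rho$ with eigenvalue $\dim\rho$. Pairing the two vectors gives $A_\rho^\pm=A_\rho$, so all shifts are even.

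By (K2) and (K3), $\mathrm{SD}_\varphi$ is the space on which every $\rho$ acts by $\dim\rho$. By the Perron--Frobenius theorem, the $\Theta_o$ form a basis of it, and on each orbit the formal degree is proportional to $n_\pi$.

The group $\Omega_\varphi$ permutes the orbits, and it preserves formal degrees and genericity. By \eqref{line}, there is at least one orbit and $\Omega_\varphi$ permutes the orbits transitively. Moreover, $\Theta=\sum_ox_o\Theta_o$ is proportional to the vector of formal degrees. The integers $\wh(\Theta_o)$ are all zero or all positive. Since $\sum_ox_o\wh(\Theta_o)=1$, they are positive, the $x_o$ are positive, and $\sum_ox_o\le1$. Now \eqref{invariants} gives
$$|\Sb_\varphi|=\sum_ox_o^2\,|S_o|\le|\Sb_\varphi|\Big(\sum_ox_o\Big)^2\le|\Sb_\varphi|.$$
So there is a single orbit $o$, with $S_o=\Sb_\varphi$ and $\wh(\Theta_o)=1$.

Thus there is a unique generic member $\pi_1$, and $n_{\pi_1}=1$. In particular the cocycle is trivial, and $\rho\mapsto\rho*\pi_1$ is a bijection $\Irr(\Sb_\varphi)\to\Pi_\varphi(G)$ up to even shifts. By uniqueness of Whittaker models, $\cW_\varphi=\hat\pi_1$. Now (P2) follows from Nakayama's lemma. Finally, (P1) holds because a representation which is nontrivial on $Z(\Gh)^\Gamma$ changes the component of $\Bun_G$.
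\end{proof}

\subsection{End of proof}

\begin{thm}\label{P}
Let $G_{\rm der}$ be simply connected and let $\varphi$ be of torus type. Then $\mathbf P(G,F,\varphi)$ holds for all but finitely many $\ell$.
\end{thm}

\begin{proof}
We use induction on the semisimple rank over $\bar F$, and for fixed rank on the order of the image of $\varphi$ in ${}^LG$. For tori the statement follows from (K1). If $\varphi$ is not supercuspidal, we apply Proposition \ref{levi}; the group $M_{\rm der}$ is simply connected and has smaller rank.

Suppose that $\varphi$ is supercuspidal and that $G$ is not a torus. The image of $\varphi$ is then a nontrivial solvable group. So it has a nontrivial cyclic quotient $\mathrm{Gal}(E/F)$. The parameter $\varphi_E$ is of torus type and has smaller image, and we apply Proposition \ref{descent}. The induction has finitely many steps, and each excludes finitely many $\ell$.
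\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $G_{\rm der}$ is simply connected and that $\varphi$ has finite image. Parts (1) and (3) follow from Theorem \ref{P} and Step 4 of the proof of Proposition \ref{descent}; for tori they are clear.

By (P1) and (P2), the functor $\cF\mapsto\cF*\cW_\varphi$ is fully faithful on all of $\Perf([\fs/S_\varphi])$. Its image generates $D_\varphi$. Indeed, an object $Y$ on a basic stratum is a summand of $\rho^**\rho*Y$, and we can choose $\rho$ so that $\rho*Y$ lies on the trivial stratum. By (K1), $D_\varphi$ is a sum of completed supercuspidal blocks. So $k_\rho*\cW_\varphi$ is a shift of an irreducible representation $\pi_\rho$, and this gives the bijection in (2). Decomposing the $W_F$-equivariant object $V\otimes k_\rho$ gives (4).

Every supercuspidal parameter has an unramified twist with finite image. Indeed, some power of the image of Frobenius centralizes $\varphi$, so a further power lies in $Z(\Gh)^{\Gamma,\circ}$. By (K1), parts (1)--(3) are unaffected by twisting.

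For general $G$, choose a $z$-extension $G'\to G$ with kernel $Z$, and let $\varphi'$ be the induced parameter of $G'$. We have $\Gh'=\Gh Z(\Gh')$. Since $\widehat Z^\Gamma$ is connected, $Z(\Gh')^\Gamma$ surjects onto it. It follows that $\varphi'$ determines the class of $\varphi$, and that $S_{\varphi'}=S_\varphi Z(\Gh')^\Gamma$. Let $b'$ be a basic lift of $b$, with $b'=1$ if $b=1$. By (K1), inflation identifies $\Pi_\varphi(G_b)$ with $\Pi_{\varphi'}(G'_{b'})$. Restriction from $S_{\varphi'}$ to $S_\varphi$ identifies the corresponding sets of irreducible representations. Inflation preserves genericity, stability and ratios of formal degrees. So (1)--(3) for $G'$ imply them for $G$.
\end{proof}

\end{document}
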